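\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Conj}{Conjecture}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\renewcommand{\partname}{Chapter}

\begin{document}
\title{Low-lying geodesics in higher rank with a given characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trace problem of McMullen, Bourgain and Kontorovich asks which integers are traces of periodic continued fractions with bounded partial quotients, that is, of closed geodesics in a fixed compact part of the modular surface. For $SL_n(\Z)$ the role of the trace passes to the characteristic polynomial. We solve the density version of this problem for every $n\ge3$. Almost every monic integer polynomial of degree $n$ with constant term $(-1)^n$ belongs to a closed geodesic in a fixed compact subset of $SL_n(\Z)\backslash SL_n(\R)/SO(n)$. Almost every such polynomial with positive trace is the characteristic polynomial of a product of matrices from one finite set of positive matrices. The exceptional sets are estimated with a power saving.

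Bibliography: 19 titles.
\end{abstract}

\tableofcontents

\part{\large Introduction}

\section{History of the problem}
Let $\Gamma_A\subset SL_2(\Z)$ consist of the products of an even number of matrices
$$
\begin{pmatrix}0&1\\1&d\end{pmatrix},\qquad 1\le d\le A.
$$
According to Zaremba's conjecture \cite{Zar}, for some $A$ the entries of these matrices exhaust the positive integers. Bourgain and Kontorovich \cite{BK} showed that they exhaust a set of density one. A proof of the whole conjecture has been announced by Shkredov \cite{Shk} and Zhang \cite{Zh}; we shall not use it.

The corresponding problem for traces goes back to questions of McMullen \cite{McM}. It is stated in \cite{BK4} in the following form.
\begin{Conj}\label{conj}
Let $A\ge2$. Every sufficiently large integer which is not excluded by a congruence is the trace of an element of $\Gamma_A$.
\end{Conj}
Elements of $\Gamma_A$ give closed geodesics which stay in a compact part of the modular surface. Such geodesics are called low-lying. Bourgain and Kontorovich obtained a level of distribution for their traces \cite{BK4} and found many of them with fundamental discriminant \cite{BK2}. Kontorovich and Zhang \cite{KZ} proved a density one theorem for traces of large subgroups of $SL_2(\Z)$ with a parabolic element. They pointed out that without such an element the available methods did not give even a positive proportion.

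We consider the same problem for $SL_n(\Z)$, $n\ge3$. A matrix now has $n-1$ invariants, the coefficients of its characteristic polynomial
\begin{equation}\label{poly}
f(x)=x^n-c_1x^{n-1}+\ldots+(-1)^{n-1}c_{n-1}x+(-1)^n,
\end{equation}
and we wish to prescribe all of them. Closed geodesics here lie in compact flats, and one cannot ask the whole flat to be low-lying. By a conjecture originating in \cite{CSD}, a compact set contains only finitely many compact orbits of the full diagonal group. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} proved that it contains $O_\varepsilon(D^\varepsilon)$ such orbits of discriminant at most $D$. We show that for single geodesics the situation is the opposite one. As far as we know, not even a positive proportion of the polynomials \eqref{poly} had been obtained for any $n\ge3$.

\section{Statement of the results}\label{results}
From now on $n\ge3$, $G=SL_n(\R)$, $\Gamma=SL_n(\Z)$ and $K=SO(n)$. We regard $X=\Gamma\backslash G$ as the space of unimodular lattices of row vectors. For a prime $p$, a \emph{$p$-neighbour} of $y\in X$ is a lattice $p^{-1/n}\Lambda$, where $\Lambda\subset y$ has index $p$. Let $\mathcal T_p$ be the operator of averaging over the $p$-neighbours. The spectral theory enters only through two known bounds.

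\begin{Le}\label{spec}
\begin{enumerate}
\item {\rm(\cite[Chapter V]{HT}, \cite{Oh})} Let $\sigma$ be a unitary representation of $G$ without nonzero invariant vectors. Its matrix coefficients tend to zero at infinity, and for $K$-invariant vectors $u,v$ one has
$$|\langle\sigma(g)u,v\rangle|\ll_n\|g\|^{-1/3}\|u\|\,\|v\|.$$
\item {\rm(\cite{COU})} On the functions of mean zero in $L^2(X)$ the norm of $\mathcal T_p$ is $O_n(p^{-1/4})$.
\end{enumerate}
\end{Le}

Next we describe the families of polynomials. Fix a concave sequence $w_0,\ldots,w_n$ with $w_0=w_n=0$ and $w_1,\ldots,w_{n-1}>0$, and put
$$
H_i=H^{w_i},\qquad \N=H_1\cdots H_{n-1}.
$$
Let $\U(H)$ be the set of integer polynomials \eqref{poly} with $|c_i|\le H_i$, so that $\#\U(H)\asymp\N$. The usual ordering by height corresponds to $w_1=\ldots=w_{n-1}=1$. We say that a property holds for \emph{almost all} $f$ if, for some $\eta>0$, it fails for only $O(\N H^{-\eta})$ polynomials in $\U(H)$.

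A \emph{block torus} is the group of all block diagonal matrices in $G$ with a given arrangement of $1\times1$ blocks and of $2\times 2$ blocks $\left(\begin{smallmatrix}s&t\\-t&s\end{smallmatrix}\right)$. There are finitely many block tori, all of dimension $n-1$. An element $b$ of a block torus is the product of a positive diagonal matrix $|b|$ and an element of $K$ commuting with it. We call $b$ \emph{ordered} if the diagonal entries of $|b|$ do not increase.

For an irreducible $f$ fix an ordered matrix $B_f$ with characteristic polynomial $f$. Its centralizer in $G$ is a block torus $T_f$. A lattice $y\in X$ with $yB_f=y$ is a module over $\OO_f=\Z[x]/(f)$. Let $Y_f$ be the set of those $y$ for which this module is invertible. It is a finite union of compact $T_f$-orbits, and we give it the Haar measure of $T_f$. For $y\in Y_f$ the curve
\begin{equation}\label{geod}
t\mapsto y\,|B_f|^tK,\qquad 0\le t\le1,
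\end{equation}
is a closed geodesic in $X/K$. The element of $\Gamma$ which closes it has characteristic polynomial $f$.

\begin{Th}\label{th-geod}
For every $\varepsilon>0$ there is a compact set $\mathcal C\subset X/K$, depending only on $n,w,\varepsilon$, with the following property. Almost all $f$ are irreducible and have a closed geodesic \eqref{geod} contained in $\mathcal C$. Moreover, the points $y$ giving such geodesics have relative measure at least $H^{-\varepsilon}$ in $Y_f$.
\end{Th}

Let $I$ be the set of indices $1\le i\le n-1$ with $2w_i>w_{i-1}+w_{i+1}$.

\begin{Th}\label{th-semi}
There is a finite set $\Sigma\subset SL_n(\Z)$ of matrices whose minors of every order $i\in I$ are all positive, with the following property. Almost all $f$ with $c_i>0$ for $i\in I$ are characteristic polynomials of products of elements of $\Sigma$.
\end{Th}

\begin{Rem}
For the ordering by height $I=\{1\}$, and $\Sigma$ consists of matrices with positive entries. For a strictly concave $w$ it consists of totally positive matrices. In all cases the semigroup generated by $\Sigma$ has no unipotent elements.
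\end{Rem}

Both theorems will be deduced from a more precise one.

\begin{Th}\label{th-main}
Let $U\subset X$ be a nonempty open set, $\varepsilon>0$ and $L\ge L_0(n,w,U,\varepsilon)$. Let $k$ be the least odd integer with $k\ge L^{-1}\log H$. Then almost all $f$ are irreducible and admit an element $b_f\in T_f$ with $b_f^k=B_f$ for which the set
$$
E_f=\{y\in Y_f:\ yb_f^{\,j}\in U\ \text{for all}\ j\in\Z\}
$$
has relative measure at least $H^{-\varepsilon}$ in $Y_f$.
\end{Th}

\begin{Rem}
These are density statements. We do not prove that the number of exceptions is finite, and we make no claim about Conjecture \ref{conj} itself. The implied constants are ineffective because the Brauer--Siegel theorem is used.
\end{Rem}

\begin{Rem}
Second moments over ensembles of matrix products were used for denominators in \cite{BK} and \cite{FK}. Enlarging a thin set of matrices to a full ball after Cauchy's inequality is a device of \cite{BK2}. Averaging along a torus orbit by Hecke correspondences belongs to Linnik's ergodic method; see \cite{EMV} and \cite{Ven}. Counting periodic points by thickening and mixing is due to Margulis; see \cite{EM}.
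\end{Rem}

\section{Notation}
The norm of a matrix is the Euclidean operator norm. We put
$$
\Omega=\{g\in G:\|g^{\pm1}\|\le2\},\qquad V_r=\{g\in G:\|g^{\pm1}-1\|<r\}.
$$
Haar measure on $G$ is normalized so that $X$ has volume one. On a finite cover $X'=\Gamma'\backslash G$ the symbol $dx$ denotes Haar measure, of total mass $[\Gamma:\Gamma']$. Means and inner products on $X'$ are taken with respect to the \emph{probability} measure. By $X(r)$ we denote the set of lattices without nonzero vectors of length less than $r$. For an ordered $b$ with $|b|=\mathrm{diag}(a_1,\ldots,a_n)$ let
$$J(b)=\prod_{i<j}a_i/a_j.$$
The roots of $f$ are numbered so that $|\lambda_1|\ge\ldots\ge|\lambda_n|$, and $D_f$ is its discriminant. The constants $C_1,C_2,C_3\ge1$ depend only on $n$. Unless stated otherwise, implied constants may depend on all fixed parameters, but not on $H$ or $f$. The number $H$ is always sufficiently large.

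\part{\large Preparation for estimating the variance}

\section{Polynomials and their tori}\label{polys}
In this section $\theta$ and $\eta$ are fixed numbers with
$$0<\theta\le\tfrac14\min_{0<i<n}w_i,\qquad 0<\eta\le w_1/2.$$
We put $P=H^\theta$ and denote by $\PP$ the set of primes in $(P,2P]$.

\begin{Le}\label{roots}
For $f\in\U(H)$ one has $|\lambda_1\cdots\lambda_i|\ll H_i$. If $f$ is irreducible, then
\begin{equation}\label{DJ}
|D_f|\ll J(B_f)=\prod_{i=1}^{n-1}|\lambda_1\cdots\lambda_i|^2\ll\N^2.
\end{equation}
\end{Le}
\begin{proof}
By concavity there is $t>0$ with $H_jt^{-j}\le H_it^{-i}$ for all $j$. Jensen's formula on the circle $|x|=t$ gives
$$
|\lambda_1\cdots\lambda_i|\,t^{n-i}\le\prod_j\max(t,|\lambda_j|)\le\sum_jH_jt^{n-j}\le(n+1)H_it^{n-i}.
$$
Now \eqref{DJ} follows from $\lambda_1\cdots\lambda_n=1$ and from $|\lambda_i-\lambda_j|\le2|\lambda_i|$ for $i<j$.
\end{proof}

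We call $f\in\U(H)$ \emph{typical} if
\begin{enumerate}
\item $f$ is irreducible;
\item $f$ has a root modulo $p$ for at least $|\PP|/(4n)$ primes $p\in\PP$;
\item $|D_f|\ge\N^2H^{-\eta}$.
\end{enumerate}
For such $f$ only $O(1)$ primes of $\PP$ divide $D_f$, and by Lemma \ref{roots}
\begin{equation}\label{normB}
H^{w_1/2}\le\|B_f\|\ll H^{w_1}.
\end{equation}

\begin{Le}\label{typical}
Almost all $f$ are typical.
\end{Le}
\begin{proof}
There are $p^{n-1}$ polynomials \eqref{poly} over $\F_p$. Each nonzero residue is a root of $p^{n-2}$ of them, so at least the fraction $1/(2n)$ of them have a root. The field $\F_{p^n}$ has more than $p^{n-1}$ elements of norm one, and $O(p^{n/2})$ of these lie in proper subfields. So for large $p$ at least the fraction $1/(2n)$ of the polynomials are irreducible.

For either property let $\xi_p(f)$ be its indicator function minus its density modulo $p$. Since $H_i\ge P^4$ for $0<i<n$, the mean of $\xi_p\xi_q$ over $\U(H)$ is $O(P^{-2})$ when $p\ne q$. Thus $\sum_{p\in\PP}\xi_p$ has mean square $O(|\PP|)$. By Chebyshev's inequality, conditions 1 and 2 fail for $O(\N/|\PP|)$ polynomials.

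The discriminant, as a polynomial in $c_1,\ldots,c_{n-1}$, contains $c_1^2\cdots c_{n-1}^2$ with coefficient one. This is seen from the leading monomial of $\prod_{i<j}(\lambda_i-\lambda_j)^2$. Hence the polynomial $\N^{-2}D_f$ in the variables $c_i/H_i\in[-1,1]$ has a coefficient equal to one. If a polynomial of degree at most $d$ in one variable has a coefficient of modulus at least $\alpha$, then it is less than $\alpha\gamma$ in modulus on $O(1)$ subintervals of $[-1,1]$ of total length $O(\gamma^{1/d})$. Applying this to each variable in turn, with $\gamma=H^{-\eta/(n-1)}$, we see that condition 3 holds for almost all $f$.
\end{proof}

\begin{Le}\label{volume}
For a typical $f$ one has $\mathrm{vol}(Y_f)\gg\N H^{-\eta}$.
\end{Le}
\begin{proof}
The volume is comparable to $h(\OO_f)R(\OO_f)$, the product of the class number and the regulator. Let $\OO$ be the maximal order and $q=[\OO:\OO_f]$. The class number formula for orders \cite[Chapter I, \S12]{Neu} gives
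$$
h(\OO_f)R(\OO_f)\gg h(\OO)R(\OO)\,q\prod_{p\mid q}(1-1/p)^n .
$$
By the Brauer--Siegel theorem \cite[Chapter XVI]{Lang}, $h(\OO)R(\OO)\gg_\gamma(|D_f|/q^2)^{1/2-\gamma}$ for every $\gamma>0$. Therefore $\mathrm{vol}(Y_f)\gg|D_f|^{1/2}H^{-\eta/2}$.
\end{proof}

Note that for an invertible ideal $\mathfrak a\subset\OO_f$ the map
\begin{equation}\label{ideal}
y\mapsto [\OO_f:\mathfrak a]^{-1/n}\,\mathfrak ay
\end{equation}
is a bijection of $Y_f$ commuting with $T_f$. So it preserves the measure.

\begin{Le}\label{escape}
For a typical $f$ at least three quarters of $Y_f$ lie in $X(2/P)$.
\end{Le}
\begin{proof}
Let $y\in Y_f$ and $0\ne v\in y$. As $f$ is irreducible,
\begin{equation}\label{index}
1\le[y:\OO_fv]=|\det(v,vB_f,\ldots,vB_f^{n-1})|\le|v|^nH^{O(1)}.
\end{equation}
By Minkowski's second theorem all successive minima of $y$ are at most $H^{O(1)}$. Fix an integer $r$, independent of $H$, such that $R=2(2P)^{r/n}/P$ exceeds this bound.

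For each prime $p\nmid D_f$ from condition 2 choose an ideal $\pp\subset\OO_f$ of index $p$. It is invertible. Let $\mathcal A$ be the set of products of $r$ distinct chosen ideals; then $|\mathcal A|\gg(P/\log P)^r$.

If $\mathfrak a\in\mathcal A$ and the image of $y$ under \eqref{ideal} is outside $X(2/P)$, then $\mathfrak ay$ contains a nonzero vector $v$ with $|v|\le R$. The lattice $y$ has $O(R^n)=O(P^{r-n})$ such vectors. The inclusion $v\in\pp y$ forces $p$ to divide the index \eqref{index}, so each $v$ serves only $O(1)$ ideals $\mathfrak a$. Averaging over $y$ and $\mathfrak a$, we find that $Y_f\setminus X(2/P)$ has relative measure $O(P^{-n}\log^rP)$.
\end{proof}

\section{The plan of the proof}
Fix $B=b^k$ close to $B_f$ and a bump function $\psi$ supported in $U$. The function
\begin{equation}\label{defF}
F(y)=\prod_{j=0}^{k-1}\psi(yb^j)
\end{equation}
detects the orbits that we need. Its mean over all periodic points with period close to $B$ turns out to be $\mu^k$, where $\mu$ is bounded below independently of $L$. So for large $L$ this mean is a very small negative power of $H$.

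To pass to a single polynomial we average $F$ over those $p$-neighbours of a periodic point, $p\in\PP$, which have the same period. This does not change $f$. If $E_f$ is empty, the average vanishes near all of $Y_f$. It is therefore enough to show that the average has small variance.

The variance is a sum over periodic points on covers of $X$, and the weight has a factor at every step of the orbit. No long free stretch is left on which mixing could be applied. Instead we show in \S\ref{chains} that each step gives its own saving. The steps of a thickened orbit are dependent, but their joint distribution is at most $C^k$ times that of independent steps. After Cauchy's inequality we may replace the former by the latter and use Lemma \ref{spec} $k$ times.

\section{Correlations along an orbit}\label{chains}
In this section the implied constants depend only on $n$. Let $b$ be ordered and $|b|=a=\mathrm{diag}(a_1,\ldots,a_n)$. A sequence $b_1,\ldots,b_r$ is called \emph{admissible} if for some $1\le t\le r$ one has
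$$
b_j=b\quad(j\ne t),\qquad b_t=be,\quad e\in V_{r_0}.
$$
Here $r_0=r_0(n)\in(0,1)$ is a sufficiently small constant. Let $\nu$ be the normalized restriction of Haar measure to $\Omega^2b\,\Omega^2$. It is invariant under $K$ on both sides.

\begin{Le}\label{domin}
Let $b_1,\ldots,b_r$ be admissible and $g_j=e_{j-1}^{-1}b_je_j$. For every measurable $Q\ge0$ on $G^r$,
$$
\int_{\Omega^{r+1}}Q(g_1,\ldots,g_r)\,de_0\ldots de_r\le O(1)^r\int Q\,d\nu^{\otimes r}.
$$
\end{Le}
\begin{proof}
The substitution $(e_0,\ldots,e_r)\mapsto(e_t,g_1,\ldots,g_r)$ preserves Haar measure, and every $g_j$ lies in $\Omega^2b\,\Omega^2$. The singular values of the elements of this set are within a factor $16$ of $a_1,\ldots,a_n$. By the formula for Haar measure in Cartan coordinates, its volume is $O(J(b))$. So it suffices to show that for fixed $g_1,\ldots,g_r$ the possible values of $e_t$ form a set of volume $O(J(b)^{-r})$.

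Suppose that $(e_j)$ and $(e'_j)$ give the same $g_j$, and put $h=e_t'e_t^{-1}$, $s=r-t$. From
$$
g_1\cdots g_t=e_0^{-1}b^te\,e_t,\qquad g_{t+1}\cdots g_r=e_t^{-1}b^se_r
$$
we get $h\in a^s\Omega^2a^{-s}$ and $ehe^{-1}\in a^{-t}\Omega^2a^t$. Consequently
\begin{equation}\label{box}
|h_{ij}|\le4(a_i/a_j)^s\quad(i\ge j),\qquad |(ehe^{-1})_{ij}|\le4(a_j/a_i)^t\quad(i<j).
\end{equation}
The $n^2$ linear forms in \eqref{box} have determinant close to $\pm1$ if $r_0$ is small. They define a symmetric convex body in $\R^{n^2}$ of volume $O(J(b)^{-r})$. Up to a constant factor, the Haar measure of a subset of $G$ is the Lebesgue measure of the cone joining it to the origin. This gives the required bound.
\end{proof}

Let $X'=\Gamma'\backslash G$ be a finite cover of $X$. For a real function $\Psi$ on $X'$ let $S(\Psi)$ be the infimum of the numbers $A$ such that $\Psi$ is an average, with respect to a probability measure, of functions
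\begin{equation}\label{smooth}
x\mapsto\int_\Omega u(xe)\varphi(e)\,de,\qquad \|u\|_\infty\le1,\quad\|\varphi\|_\infty\le A,
\end{equation}
with real $u$ and $\varphi$. We extend $\varphi$ by zero outside $\Omega$. The product of two functions \eqref{smooth} equals
$$\int_{\Omega^2}\int_\Omega u(xe)u'(xeh)\,\varphi(e)\varphi'(eh)\,de\,dh,$$
whence
\begin{equation}\label{product}
S(\Psi\Psi')\ll S(\Psi)S(\Psi').
\end{equation}

Let $\pi(g)u(x)=u(xg)$, let $\Pi$ be the projection of $L^2(X')$ onto the constants, and let $\pi_0(g)=\pi(g)-\Pi$. A function is identified with the operator of multiplication by it.

\begin{Le}\label{chain}
For $r\ge1$ and an admissible sequence $b_1,\ldots,b_r$ one has
$$
\bigl|\langle\Psi_0\pi_0(b_1)\Psi_1\cdots\pi_0(b_r)\Psi_r1,1\rangle\bigr|\le C_1^{\,r}\|b\|^{-r/6}\prod_{j=0}^rS(\Psi_j).
$$
The constant $C_1$ does not depend on the cover.
\end{Le}
\begin{proof}
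By linearity we may assume that each $\Psi_j$ has the form \eqref{smooth}, with data $u_j,\varphi_j,A_j$. As an operator, $\Psi_j=\int\varphi_j(e)\pi(e)u_j\pi(e)^{-1}de$. So the inner product equals
$$
\int_{\Omega^{r+1}}q(g_1,\ldots,g_r)\prod_j\varphi_j(e_j)\,de_j,\qquad
q=\langle u_0\pi_0(g_1)u_1\cdots\pi_0(g_r)u_r1,1\rangle,
$$
where $g_j=e_{j-1}^{-1}b_je_j$. By Cauchy's inequality and Lemma \ref{domin}, its square is at most $O(1)^r\prod_jA_j^2\int q^2\,d\nu^{\otimes r}$.

Put $W=\int\pi_0(g)\otimes\pi_0(g)\,d\nu(g)$ and $\tilde u_j=u_j\otimes u_j$. Then
$$
\int q^2\,d\nu^{\otimes r}=\langle\tilde u_0W\tilde u_1\cdots W\tilde u_r1,1\rangle_{L^2(X'\times X')}\le\|W\|^r.
$$
Let $L_0^2$ be the space of functions of mean zero on $X'$. The operator $W$ vanishes on the orthogonal complement of $L_0^2\otimes L_0^2$. The representation on $L_0^2\otimes L_0^2$ has no invariant vectors, since its matrix coefficients tend to zero. The measure $\nu$ is $K$-invariant on both sides and is supported where $\|g\|\ge\|b\|/16$. Hence $\|W\|\ll\|b\|^{-1/3}$ by Lemma \ref{spec}.
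\end{proof}

\section{Sums over periodic points}
Put $\delta=1/P$. Let $\omega_1$ be the indicator function of $V_\delta$ divided by its volume, and let $\omega=\omega_1*\omega_1$, $\Phi=\omega*\omega$. These functions are nonnegative, have integral one, and are invariant under inversion. Besides,
\begin{equation}\label{Phi}
\mathrm{supp}\,\Phi\subset V_{5\delta},\qquad \Phi\gg\delta^{1-n^2}\ \text{on}\ V_{\delta/2}.
\end{equation}
Let $b$ be ordered and $B=b^k$. For a function $\Psi$ on a finite cover $X'$ define
$$
\mathcal I(\Psi)=\int_{X'}\ \sum_{g\in G:\ xg=x}\Phi(B^{-1}g)\prod_{j=0}^{k-1}\Psi(xb^j)\,dx.
$$
Let $M_r$ be the mean of $\prod_{j=0}^{r-1}\Psi(xb^j)$, and $M_0=1$.

Suppose that the degree $d$ of the cover is at most $P^{3n}$. For $A\ge1$ we call $\Psi$ an \emph{$A$-weight} if
\begin{enumerate}
\item $0\le\Psi\le1$, the mean $m$ of $\Psi$ is at least $1/A$, and the support of $\Psi$ lies over $X(1/P)$;
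\item $S(\Psi)\le A$, and $|\Psi(xe)-\Psi(x)|\le A\|e-1\|$ for all $x\in X'$, $e\in G$.
\end{enumerate}

\begin{Le}\label{closed}
There are constants $C_2,C_3$ with the following property. Let $\Psi$ be an $A$-weight, let $\|b\|\le A_1$, and suppose that
\begin{equation}\label{tau}
\tau:=C_2A\|b\|^{-1/12}\le\frac1{10A}.
\end{equation}
Then there are numbers $\mu\in[m/2,1]$ and $c\asymp1$, determined by the sequence $(M_r)$, such that
\begin{gather}
M_r=c\mu^r+O(\tau^r)\qquad(r\ge0),\label{open}\\
\mathcal I(\Psi)=\mu^k\bigl(1+O(P^{-\beta})\bigr)+O(P^{C_3}\tau^k).\label{cyc}
\end{gather}
Also,
\begin{equation}\label{mass}
\int_{X(1/P)}\ \sum_{g:\ yg=y}\Phi(B^{-1}g)\,dy\le1+O(P^{C_3}\tau^k).
\end{equation}
The number $\beta\in(0,\frac14]$ and the implied constants depend only on $n,A,A_1$.
\end{Le}
\begin{proof}
Take $C_2=2C_1^{1/2}$ and $\rho=\tau^2/4=C_1A^2\|b\|^{-1/6}$. Write $N=\pi_0(b)$ and $\kappa_r=\langle\Psi(N\Psi)^r1,1\rangle$. Then $\kappa_0=m$, and $|\kappa_r|\le\rho^r$ for $r\ge1$ by Lemma \ref{chain}.

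\textbf{Step 1. The generating function.} Put $Q(z)=\sum_{r\ge0}\kappa_rz^{r+1}$. Substituting $\pi(b)=\Pi+N$ into $M_r$ and grouping the terms by the first occurrence of $\Pi$, we obtain
$$
\sum_{r\ge0}M_rz^r=\frac1{1-Q(z)}.
$$
Let $R=2/\tau=\rho^{-1/2}$; by \eqref{tau}, $mR\ge20$. For $|z|\le R$ we have
$$
|Q(z)-mz|\le2\rho|z|^2\le2,\qquad|Q'(z)-m|\le4\rho|z|.
$$
By Rouch\'e's theorem $1-Q$ has exactly one zero $z_0$ in this disc, and it is simple and real. The first inequality gives $|z_0|\le3/m$, and then $|1-mz_0|\le1/20$. Put $\mu=1/z_0$ and $c=\mu/Q'(z_0)$; thus $\mu\ge m/2$ and $c\asymp1$.

On the circle $|z|=R/2=1/\tau$ both $1/(1-Q)$ and $zQ'/(1-Q)$ are $O(1)$. The residue theorem now gives \eqref{open}, which implies $\mu\le1$. For the coefficient of $z^k$ in $zQ'/(1-Q)$ it gives
\begin{equation}\label{coef}
\sum_{r=0}^{k-1}(r+1)\kappa_rM_{k-1-r}=\mu^k+O(\tau^k).
\end{equation}

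\textbf{Step 2. Opening the orbit.} For $z\in X'$ let $\omega_z(x)=d\sum_{\gamma\in\Gamma'}\omega(z^{-1}\gamma x)$. Then $\langle\omega_z,u\rangle=(\pi(\omega)u)(z)$ for real $u$; in particular $\omega_z$ has mean one. Unfolding the convolution $\Phi=\omega*\omega$ gives
\begin{equation}\label{kernel}
\sum_{g:\ xg=x}\Phi(B^{-1}g)=d^{-2}\int_{X'}\omega_z(x)\,\omega_z(xB)\,dz.
\end{equation}
Hence $\mathcal I(\Psi)$ is the mean over $z$ of
\begin{equation}\label{word}
\langle\omega_z(\Psi\pi(b))^k\omega_z1,1\rangle.
\end{equation}

Suppose that $z$ lies over $X(1/(2P))$. It has a representative with $\|z^{\pm1}\|\ll P^n$ after multiplication on the left by an element of $\Gamma$. So the set $\Gamma\cap z\Omega^2z^{-1}$ has at most $P^{O_n(1)}$ elements. Since $\omega_z$ is the periodization of $d\omega_1$ smoothed by $\omega_1$, it follows that
\begin{equation}\label{Somega}
S(\omega_z)\ll P^{O_n(1)}.
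\end{equation}
In the case $X'=X$, Lemma \ref{chain} with $r=1$ and with $B$ in place of $b$ shows that $\langle\omega_z,\pi(B)\omega_z\rangle=1+O(P^{O_n(1)}\|B\|^{-1/6})$ for such $z$. Together with \eqref{kernel} this proves \eqref{mass}.

\textbf{Step 3. The expansion.} Substitute $\pi(b)=\Pi+N$ into \eqref{word}. The term containing no $\Pi$ vanishes unless $\omega_z\Psi\ne0$, and in that case \eqref{Somega} applies. By \eqref{product} and Lemma \ref{chain} this term is $O(P^{C_3}\rho^k)$.

Group the other terms by the number $s$ of factors $N$ before the first $\Pi$ and the number $t$ of them after the last $\Pi$. Put $u_s=\Psi(N\Psi)^s1$ and $v_t=(N^*\Psi)^t1$. The group $(s,t)$ contributes
$$\langle\omega_z,u_s\rangle\,M_{k-1-s-t}\,\langle\omega_z,v_t\rangle.$$
Taking the mean over $z$, we obtain
\begin{equation}\label{expan}
\mathcal I(\Psi)=\sum_{s+t\le k-1}\langle\pi(\Phi)u_s,v_t\rangle M_{k-1-s-t}+O(P^{C_3}\tau^k).
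\end{equation}

\textbf{Step 4. Removing $\Phi$.} We have $\langle u_s,v_t\rangle=\kappa_{s+t}$. Let
$$\Delta_{s,t}=\langle\pi(\Phi)u_s,v_t\rangle-\kappa_{s+t}.$$
For $t=0$ this is zero. For $t\ge1$ and $e\in V_{5\delta}$ the number
$$
\langle\pi(e)u_s,v_t\rangle=\langle(\Psi N)^{t-1}\Psi\pi_0(be)\Psi(N\Psi)^s1,1\rangle
$$
is covered by Lemma \ref{chain}. So $|\Delta_{s,t}|\le2\rho^{s+t}$.

On the other hand, $\|v_t\|_2\le1$, $|u_s|\le2^s$ and $\|b^{-1}eb-1\|\le A_1^n\|e-1\|$. By induction on $s$,
$$|u_s(xe)-u_s(x)|\le\Lambda^{s+1}\|e-1\|,\qquad\Lambda=2A+A_1^n.$$
So $|\Delta_{s,t}|\le5\delta\Lambda^{s+1}$. Choose $\beta\in(0,\frac14]$ with $\Lambda^\beta\le2$. The geometric mean of the two bounds, with exponents $1-\beta$ and $\beta$, is $O(\delta^\beta\tau^{s+t})$.

Finally, $\tau\le\mu/5$ and $M_r\ll\mu^r$. Thus the numbers $\Delta_{s,t}$ contribute $O(\delta^\beta\mu^k)$ to \eqref{expan}, and \eqref{cyc} follows from \eqref{coef}.
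\end{proof}

\part{\large The variance. Proofs of the theorems}

\section{The choice of parameters}\label{param}
Let $U$ and $\varepsilon$ be as in Theorem \ref{th-main}. Smoothing the indicator function of a small ball, we obtain a function $0\le\psi\le1$ with compact support in $U$ and positive mean $m_\psi$. It is Lipschitz in the above sense, and $S(\psi)<\infty$. These bounds are preserved when $\psi$ is pulled back by a $G$-equivariant map $X'\to X$.

By \eqref{product} there is $A=A(n,U)\ge2/m_\psi^2$ such that any such pull-back, and any product of two of them, satisfies condition 2 in the definition of an $A$-weight. Put
$$
\theta=\min\Bigl\{\frac{w_1}{24(C_3+1)},\ \frac14\min_{0<i<n}w_i\Bigr\},\qquad P=H^\theta.
$$

Let $B$ be an ordered matrix satisfying \eqref{normB}. Since $k$ is odd, $B$ has a $k$-th root $b$ in the same block torus. It is ordered, and
$$
e^{w_1L/3}\le\|b\|\le A_1:=e^{2w_1L}.
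$$
We take $L_0$ so large that for $L\ge L_0$ condition \eqref{tau} holds and
\begin{equation}\label{Lchoice}
(2C_2A)^{4k}\le\min\{P^{1/4},H^\varepsilon\}.
\end{equation}
Let $\beta$ be given by Lemma \ref{closed}, and put $\eta=\theta\beta/3$. Typical polynomials are understood with these $\theta$ and $\eta$.

By \eqref{normB} we have $\tau^k\le(C_2A)^kH^{-w_1/24}$. Every number $\mu$ supplied by Lemma \ref{closed} is at least $1/(2A)$. Therefore
\begin{equation}\label{small}
\mu^{-4k}\le P^{1/4},\qquad\mu^{-k}P^{C_3}\tau^k\le P^{-3/4}.
\end{equation}
So for every $A$-weight the formulas \eqref{open} and \eqref{cyc} take the form
\begin{equation}\label{short}
\mathcal I(\Psi)=\mu^k\bigl(1+O(P^{-\beta})\bigr),\qquad
\frac{M_{2k}}{M_k}=\mu^k\bigl(1+O(P^{-\beta})\bigr).
\end{equation}
From now on $\mu$ and $M_r$ refer to the weight $\psi$ on $X$.

\section{The estimate of the variance}
On the set of pairs $(y,g)\in X\times G$ with $yg=y$ define a measure $\mm$ by
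$$
\int Q\,d\mm=\int_X\ \sum_{g:\ yg=y}\Phi(B^{-1}g)\,Q(y,g)\,dy.
$$
With $F$ from \eqref{defF} put
$$
Z_p(y,g)=\sum_{y':\ y'g=y'}F(y'),\qquad Z=\frac1{|\PP|}\sum_{p\in\PP}Z_p,
$$
where $y'$ runs over the $p$-neighbours of $y$.

\begin{Le}\label{moments}
For distinct $p,q\in\PP$ one has
\begin{gather}
\int Z_p\,d\mm=\mu^k\bigl(1+O(P^{-\beta})\bigr),\qquad\int Z_p^2\,d\mm\ll\mu^k,\label{first}\\
\int Z_pZ_q\,d\mm=\mu^{2k}\bigl(1+O(P^{-\beta})\bigr).\label{second}
\end{gather}
\end{Le}
\begin{proof}
Consider three spaces:
\begin{itemize}
\item[] $X_1$: pairs $(y,y')$, where $y'$ is a $p$-neighbour of $y$;
\item[] $X_2$: triples $(y,y',y'')$, where $y',y''$ are distinct $p$-neighbours of $y$;
\item[] $X_3$: triples $(y,y',y'')$, where $y'$ is a $p$-neighbour and $y''$ is a $q$-neighbour of $y$.
\end{itemize}
The group $\Gamma$ maps onto $SL_n(\F_p)\times SL_n(\F_q)$, and $SL_n(\F_p)$ is doubly transitive on hyperplanes. So $G$ is transitive on each $X_i$. The coordinate $y$ makes $X_i$ a cover of $X$ of degree at most $P^{3n}$. The coordinates $y',y''$ are $G$-equivariant maps to $X$, so they preserve the probability measures.

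A sublattice of index $p$ in $y$ contains $py$. Hence $\psi(y')\ne0$ implies that all nonzero vectors of $y$ have length $\gg p^{1/n-1}$, and so $y\in X(1/P)$. Thus $\psi(y')$ is an $A$-weight on $X_1$ and on $X_2$, with the same numbers $M_r$ and $\mu$ as $\psi$.

The integral of $Z_p$ is $\mathcal I(\psi(y'))$ computed on $X_1$. Since $F\le1$, the integral of $Z_p^2$ is at most the sum of the values of $\mathcal I(\psi(y'))$ on $X_1$ and on $X_2$. So \eqref{first} follows from \eqref{short}.

The integral of $Z_pZ_q$ is $\mathcal I(\Psi)$ for $\Psi=\psi(y')\psi(y'')$ on $X_3$. Let $M_r'$ be the corresponding means, and $F_r(y)=\prod_{j<r}\psi(yb^j)$. By the second part of Lemma \ref{spec},
$$
M_r'=\langle\mathcal T_pF_r,\mathcal T_qF_r\rangle=M_r^2+O(P^{-1/2})
$$
uniformly in $r$. The case $r=1$ shows that $\Psi$ is an $A$-weight. For $r=k$ and $r=2k$ we have $M_r^2\gg\mu^{4k}\ge P^{-1/4}$. Consequently
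$$M_{2k}'/M_k'=(M_{2k}/M_k)^2\bigl(1+O(P^{-1/4})\bigr).$$
Applying \eqref{short} to $\Psi$ and to $\psi$, we obtain \eqref{second}.
\end{proof}

\begin{Le}\label{variance}
One has
$$
\int_{y\in X(1/P)}(\mu^{-k}Z-1)^2\,d\mm\ll H^{-3\eta}.
$$
\end{Le}
\begin{proof}
We have just seen that $Z$ vanishes for $y\notin X(1/P)$. So the integral equals
$$
\mu^{-2k}\int Z^2\,d\mm-2\mu^{-k}\int Z\,d\mm+\int_{y\in X(1/P)}d\mm.
$$
By Lemma \ref{moments} the first term is at most $1+O(P^{-\beta}+\mu^{-k}/|\PP|)$, and the second is $-2+O(P^{-\beta})$. The third is bounded by \eqref{mass}. In view of \eqref{small} the sum is $O(P^{-\beta})$, and $P^{-\beta}=H^{-3\eta}$.
\end{proof}

\section{The proof of Theorem \ref{th-main}}
By Lemma \ref{typical} we may consider typical polynomials only. Let $c_0>0$ be a small constant depending on $n$. The matrices $B_f$ lie in finitely many tori of dimension $n-1$ and satisfy \eqref{normB}. So they can be divided into $O((\delta^{-1}\log H)^{n-1})$ cells with the following property: the matrices of a cell lie in one torus $T$, and any two of them differ by a factor $\exp\zeta$, where $\zeta\in\mathrm{Lie}\,T$ and $\|\zeta\|\le c_0\delta$.

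Fix a cell and a matrix $B$ from it, and choose $b$ as in \S\ref{param}. For $B_f=B\exp\zeta$ in this cell put $b_f=b\exp(\zeta/k)$, so that $b_f^k=B_f$. Call $f$ \emph{exceptional} if the relative measure of $E_f$ in $Y_f$ is less than $\mu^k/(16n)$. By \eqref{Lchoice} we have $\mu^k/(16n)\ge H^{-\varepsilon}$, so it suffices to count the exceptional polynomials. We estimate from below the contribution of each of them to the integral in Lemma \ref{variance}.

\textbf{Step 1.} Unfold the sum over each conjugacy class of $\Gamma$ which is conjugate to $B_f$ in $G$. Keeping only the invertible modules, we find that for $Q\ge0$ the pairs $(y,g)$, where $g$ has characteristic polynomial $f$, contribute to $\int Q\,d\mm$ at least
\begin{equation}\label{orbital}
\int_{T\backslash G}\Phi(B^{-1}h^{-1}B_fh)\int_{Y_f}Q(yh,h^{-1}B_fh)\,dy\,dh.
\end{equation}
Let $\mathfrak q$ be the orthogonal complement of $\mathrm{Lie}\,T$ in $\mathrm{Lie}\,G$; its dimension is $n^2-n$. The map $\xi\mapsto T\exp\xi$ is a chart of $T\backslash G$ near $0\in\mathfrak q$. We restrict \eqref{orbital} to $h=\exp\xi$ with
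\begin{equation}\label{tube}
\xi\in\mathfrak q,\qquad\|b^{-j}\xi b^j\|\le c_0\delta\quad(0\le j\le k).
\end{equation}
Conjugation by $|b|$ is a self-adjoint operator on $\mathfrak q$. The product of its eigenvalues exceeding one is $J(b)$, and the same holds for its inverse. So the set \eqref{tube} has measure $\gg\delta^{n^2-n}J(B)^{-1}$. On this set
$$
B^{-1}h^{-1}B_fh=(B^{-1}h^{-1}B)\exp(\zeta)\,h\in V_{\delta/2},
$$
and by \eqref{Phi} the factor $\Phi$ in \eqref{orbital} is $\gg\delta^{1-n^2}$.

\textbf{Step 2.} Fix $h$ as in \eqref{tube}, and let $y\in Y_f$. The $p$-neighbours of $yh$ fixed by $h^{-1}B_fh$ are the lattices $y'h$, where $p^{1/n}y'$ is a submodule of index $p$ in $y$. Since $y$ is invertible, these submodules are $\pp y$, where $\pp$ is an ideal of index $p$. There are at most $n$ such ideals. If $p\nmid D_f$, they are invertible, and $y\mapsto y'$ is the measure preserving map \eqref{ideal}.

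Suppose that $y'\in Y_f$ and $F(y'h)\ne0$. Then for $0\le j<k$
$$
y'b_f^{\,j}=y'hb^j\cdot(b^{-j}h^{-1}b^j)\exp(j\zeta/k)\in(\mathrm{supp}\,\psi)\,V_\delta\subset U.
$$
As $y'b_f^k=y'$, this means that $y'\in E_f$. Only $O(1)$ primes of $\PP$ divide $D_f$. So for an exceptional $f$ the mean of $Z(yh,h^{-1}B_fh)$ over $y\in Y_f$ is at most
$$
n\cdot\frac{\mu^k}{16n}+O\Bigl(\frac1{|\PP|}\Bigr)\le\frac{\mu^k}8.
$$
Hence $Z\le\mu^k/2$ for at least three quarters of the points $y$. By Lemma \ref{escape}, $yh\in X(1/P)$ for at least three quarters of them. Both conditions hold on at least half of $Y_f$, and there $(\mu^{-k}Z-1)^2\ge1/4$.

\textbf{Step 3.} By the two previous steps, \eqref{DJ} and Lemma \ref{volume}, an exceptional polynomial contributes
$$
\gg\delta^{1-n}J(B)^{-1}\mathrm{vol}(Y_f)\gg\delta^{1-n}\N^{-1}H^{-\eta}
$$
to the integral in Lemma \ref{variance}. Different polynomials correspond to disjoint sets of pairs $(y,g)$. So the cell contains $O(\delta^{n-1}\N H^{-2\eta})$ exceptional polynomials. Summing over the cells, we obtain
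$$O\bigl(\N H^{-2\eta}\log^{n-1}H\bigr)=O(\N H^{-\eta})$$
exceptional polynomials in all. \qed

\section{The proofs of Theorems \ref{th-geod} and \ref{th-semi}}
\begin{proof}[Proof of Theorem \ref{th-geod}]
Apply Theorem \ref{th-main} with a fixed relatively compact $U$ and with $L=L_0$. By Lemma \ref{roots}, $\|b_f\|\le A_1$. Let $y\in E_f$ and $t=(j+s)/k$, where $j\in\Z$ and $0\le s<1$. Then
$$y|B_f|^tK=yb_f^{\,j}|b_f|^sK.$$
So the whole geodesic \eqref{geod} lies in the image of the compact set $\overline U\cdot\{g:\|g\|\le A_1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-semi}]
Put $\alpha=\min_{i\in I}(2w_i-w_{i-1}-w_{i+1})$. We may discard the polynomials with $0<c_i<H_iH^{-\alpha/4}$ for some $i\in I$. For the remaining ones $|\lambda_1\cdots\lambda_i|\gg H_iH^{-\alpha/4}$ when $i\in I$. By Lemma \ref{roots},
$$
\Bigl|\frac{\lambda_i}{\lambda_{i+1}}\Bigr|=\frac{|\lambda_1\cdots\lambda_i|^2}{|\lambda_1\cdots\lambda_{i-1}|\,|\lambda_1\cdots\lambda_{i+1}|}\gg H^{\alpha/2}\qquad(i\in I).
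$$
Thus a block of $B_f$ ends at the place $i$. Also $c_i=\lambda_1\cdots\lambda_i(1+o(1))$, so $\lambda_1\cdots\lambda_i>0$. Since $k$ is odd, the leading minor $\Delta_i$ of order $i$ of $b_f$ is positive too. For the exterior power of $b_f$ this gives
\begin{equation}\label{wedge}
\Delta_i^{-1}\wedge^ib_f=\mathrm{diag}(1,0,\ldots,0)+O_n(e^{-\alpha L/3}).
\end{equation}

Orthonormalize the columns of a totally positive matrix. We get $h_*\in K$ such that, for each $i$, all minors of order $i$ in its first $i$ columns are positive. The same holds for the first $i$ rows of $h_*^{-1}$. Choose a bounded open neighbourhood $\mathcal V$ of $h_*$ on which all these minors of $h$ and $h^{-1}$ are bounded below by a positive constant. Apply Theorem \ref{th-main} to the image $U$ of $\mathcal V$ in $X$, with $\varepsilon=1$ and a large $L$.

For $y\in E_f$ write $yb_f^{\,j}=\Gamma h_j$, where $h_j\in\mathcal V$ and $h_k=h_0$. Then
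$$
\gamma_j=h_{j-1}b_fh_j^{-1}\in\Gamma,\qquad\gamma_1\cdots\gamma_k=h_0B_fh_0^{-1}.
$$
By \eqref{wedge}, for sufficiently large $L$ all entries of $\wedge^i\gamma_j$ are positive when $i\in I$. Moreover $\|\gamma_j\|\ll A_1$, so the matrices $\gamma_j$ belong to a finite set $\Sigma$ which does not depend on $f$ or $H$. Their product has characteristic polynomial $f$.
\end{proof}

\end{document}
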